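\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{question}{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Nc}{\mathcal{N}}
\newcommand{\Fl}{\mathcal{F}}
\newcommand{\Lie}{\mathcal{L}}
\newcommand{\vg}{\nabla^{\mathrm v}}
\newcommand{\hg}{\nabla^{\mathrm h}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\grad}{grad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\osc}{osc}

\begin{document}

\title[Splitting and higher rank rigidity without conjugate points]
{Bounded distance geodesic foliations, splitting, and higher rank rigidity without conjugate points}
\author{Claude}
\date{Autonomous unpublished manuscript}

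\begin{abstract}
On a closed manifold without conjugate points, the axes of a central element of the fundamental group foliate the universal cover by lines at bounded distance. We prove that the metrics for which this foliation gives an isometric splitting form an open and closed subset of the space of metrics without conjugate points. We also prove that a metric without conjugate points near an irreducible locally symmetric metric of higher rank is locally symmetric, and that one near a product of two metrics with transitive geodesic flows is a product. These are local versions, with no curvature assumption on the perturbed metric, of the center, splitting and higher rank rigidity theorems of nonpositive curvature.
\end{abstract}
\maketitle

\section{Introduction}

A complete Riemannian manifold has no conjugate points when any two points of its universal cover lie on exactly one geodesic. Nonpositive curvature implies this, and one would like to know which rigidity theorems of nonpositive curvature survive under the weaker hypothesis. The model result is the flatness of tori without conjugate points, due to E.~Hopf \cite{Hop48} in dimension two and to Burago and Ivanov \cite{BI94} in general. The Flat Strip Theorem does not survive \cite{Bur92}. Burns and Knieper \cite{BK91} conjectured that it does when the strip is the whole plane: a plane without conjugate points that is foliated by lines at finite Hausdorff distance should be flat. Ge and Guijarro \cite{GG23} proved this for planes admitting total curvature. Ge \cite{Ge26} has recently proved it in general, building on his work with Chen \cite{CG26}.

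In higher dimensions one expects such a foliation to split off a line, and closed manifolds supply natural examples. Let $M$ be closed, and let $\Nc(M)$ be the set of smooth metrics on $M$ without conjugate points, with the $C^\infty$ topology. If $z\ne1$ is central in $\pi_1(M)$ and $g\in\Nc(M)$, the axes of $z$ foliate the universal cover $\tilde M$ by lines at finite Hausdorff distance (Lemma \ref{lem:basic}). We say that $g$ \emph{splits along $z$} if $\tilde M$ is a Riemannian product $N\times\R$ whose lines $\{x\}\times\R$ are these axes.

For closed manifolds of nonpositive curvature, the Flat Strip Theorem underlies three classical results.
\begin{itemize}
\item The metric splits along every central element \cite{LY72}.
\item If $\pi_1(M)$ is a direct product with trivial center, then $M$ is a Riemannian product \cite{GW71,LY72}.
\item If $M$ carries an irreducible locally symmetric metric of noncompact type and rank at least two, then the given metric is locally symmetric \cite{BGS85,Ebe83}.
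\end{itemize}
Here \emph{irreducible} means that no finite cover is a Riemannian product.

\begin{question}
Do these three theorems hold for metrics without conjugate points?
\end{question}

The algebraic side of the first theorem was settled by Ivanov and Kapovitch \cite{IK14}, following Croke and Schroeder \cite{CS86}. On the metric side, Croke and Kleiner proved rigidity of manifolds with a parallel vector field under conjugacy of geodesic flows \cite{CK94}, and of $N\times\R$ under compactly supported perturbations without conjugate points \cite{CK98}. On the other hand, a closed $3$-manifold without conjugate points need not admit any nonpositively curved metric \cite{OAI26}. Beyond the flat case, we know of no earlier answer to the Question, even for metrics close to the model.

We answer the Question near the model metrics. Since splitting and local symmetry are closed conditions, this also gives conclusions on whole connected components of $\Nc(M)$.

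\begin{theorem}\label{thm:center}
Let $M$ be a closed manifold and $z\neq1$ a central element of $\pi_1(M)$. The metrics that split along $z$ form an open and closed subset of $\Nc(M)$. In particular, every metric in a connected component of $\Nc(M)$ that contains a nonpositively curved metric splits along $z$.
\end{theorem}

\begin{theorem}\label{thm:rank}
Let $(M,g_0)$ be a closed irreducible locally symmetric space of noncompact type and rank at least two. Every metric in some neighborhood of $g_0$ in $\Nc(M)$ is locally symmetric. If the universal cover is an irreducible symmetric space, the neighborhood can be taken in the $C^2$ topology.
\end{theorem}

By Mostow rigidity, the whole component of $g_0$ in $\Nc(M)$ is then obtained from $g_0$ by diffeomorphisms and rescaling of the de Rham factors.

\begin{theorem}\label{thm:product}
Let $(M,g_0)$ be the product of two closed manifolds without conjugate points whose geodesic flows are topologically transitive. Every metric in some neighborhood of $g_0$ in $\Nc(M)$ is isometric to a product metric. If $M$ is a product of two closed surfaces of genus at least two, the metrics isometric to a product of surfaces form an open and closed subset of $\Nc(M)$.
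\end{theorem}

Transitivity holds, for instance, in negative curvature. We do not know whether $\Nc(M)$ has other components in these situations, so the Question remains open in full generality.

The proofs have two parts. Suppose that $g_j\to g_0$ in $\Nc(M)$. A parallel symmetric tensor of $g_0$ is almost a first integral for the geodesic flow of $g_j$, and we rescale its derivative along that flow to unit size. The first part shows that the rescaled errors cannot escape to high frequencies.

We regard symmetric tensors as homogeneous polynomials on the fibers of $TM$. We write $X$ and $X_j$ for the geodesic vector fields of $g_0$ and $g_j$. Unlabeled norms and operators refer to $g_0$. For a parallel symmetric tensor $P$ we put
\[
(X_Pf)(v)=(\nabla_{\grad P(v)}f)(v),
\]
where $\grad$ is the gradient in the fiber.

\begin{definition}
Let $g_j\in\Nc(M)$ have uniformly bounded curvature and converge in $C^1$ to a smooth metric $g_0$. A sequence of symmetric $m$-tensors $f_j$ is \emph{admissible} if
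\begin{enumerate}
\item $f_j=X_jI_j$ for some smooth function $I_j$ on the unit tangent bundle of $g_j$;
\item $f_j$ is bounded in $L^2$, and $\dv f_j\to0$ in $H^{-1}$.
\end{enumerate}
\end{definition}

No bound on $I_j$ is required.

\begin{prop}\label{prop:compact}
An admissible sequence has a subsequence converging strongly in $L^2$. The limit $f$ satisfies $\dv f=0$, and for every parallel symmetric tensor $P$ of $g_0$ there is $y\in L^2(SM)$ with
\begin{equation}\label{eq:limit}
X_Pf=Xy .
\end{equation}
\end{prop}

The second part restricts \eqref{eq:limit} to the flats of $g_0$. There it becomes a local differential equation for $f$ (Proposition \ref{prop:flats}), from which we deduce in each case that $f=0$.

Several of the tools come from elsewhere. We use the Pestov identity together with Green's Riccati solution as in \cite{PSU15}. The gain of compactness is a form of velocity averaging \cite{GLPS88}. Restriction to flats is a standard device in the infinitesimal rigidity of compact symmetric spaces \cite{GaG04}. Gauge fixing followed by interpolation is used as in \cite{CDS00,GL19}.

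\subsection{Some properties of closed manifolds without conjugate points}

The following facts are known; see \cite{Gre58,Ebe73} for the first, and \cite{CS86,IK14} for the others. We write $R(v)=R(\cdot,v)v$.

\begin{lemma}\label{lem:basic}
Let $g\in\Nc(M)$ have sectional curvature at least $-\Lambda^2$.
\begin{enumerate}
\item There is a measurable field of symmetric maps $U(v)\colon v^\perp\to v^\perp$ on $SM$, smooth along geodesics, with $XU+U^2+R=0$ and $|U|\le\Lambda$. Every bounded perpendicular Jacobi field satisfies $J'=UJ$.
\item Let $1\neq\gamma\in\pi_1(M)$ have centralizer $C(\gamma)$. The function $d_\gamma(x)=d(x,\gamma x)$ is smooth and proper on $\tilde M/C(\gamma)$. Its critical points are the points on axes of $\gamma$, and they are global minima.
\item If $z\ne1$ is central, its axes are the integral curves of a smooth unit vector field $V_g$ on $M$. The flow of $V_g$ is periodic, the dual $1$-form $V_g^\flat$ is closed, and $V_g$ depends continuously on $g$ in the $C^\infty$ topology.
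\end{enumerate}
\end{lemma}

\begin{proof}
We recall (2) and (3). The critical points are identified by the first variation formula. Axes are lines, so on an axis $d_\gamma$ equals $\lim d(x,\gamma^mx)/m$, which is a lower bound for $d_\gamma$ everywhere. Properness holds because only finitely many conjugates of $\gamma$ move a point of a compact fundamental domain by a given bounded amount.

If $z$ is central, $d_z$ has a maximum on $M$, so it is a constant $\ell$. Then $V_g(x)=\ell^{-1}\exp_x^{-1}(zx)$ has period $\ell$, and it is continuous in $g$ by the implicit function theorem. Variations through axes give periodic Jacobi fields. Hence $\nabla V_g=U(V_g)$ on $V_g^\perp$, and $\nabla V_g$ is symmetric.
\end{proof}

In particular, $g$ splits along $z$ if and only if $V_g$ is a Killing field.

Let $D$ be the symmetrized covariant derivative, so that $Xu=Du$ on symmetric tensors. Its symbol is injective. Hence every symmetric tensor is the orthogonal sum of a \emph{potential} tensor $Dw$ and a \emph{solenoidal} (divergence free) one. Moreover $\|w\|_{H^{s+1}}\le C\|Dw\|_{H^s}$ for $w\perp\ker D$ and all real $s$; we call this Korn's inequality. A solenoidal tensor that equals $Dw$ for some distribution $w$ is zero, because $\dv D$ is elliptic.

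We will also use the solenoidal gauge \cite{Ebi70}. Suppose that $g_0$ has no Killing fields and $g_j\to g_0$ in $C^2$. Apply the implicit function theorem to the elliptic equation $\dv_{\phi^*g_0}g_j=0$, for $\phi\in C^{2,\alpha}$. This gives smooth diffeomorphisms $\phi_j$ such that $(\phi_j)_*g_j$ is solenoidal and converges to $g_0$ in $C^1$. If $g_j\to g_0$ smoothly, the new metrics also converge smoothly.

\section{Almost first integrals}

Let $\vg$ and $\hg$ be the vertical and horizontal gradients on $SM$, with values in $v^\perp$. On any closed $n$-manifold we have \cite{PSU15}
\[
[X,\vg]=-\hg,\qquad [X,\hg]=R\vg,
\]
and the Pestov identity
\[
\|\vg XI\|^2=\|X\vg I\|^2-(R\vg I,\vg I)+(n-1)\|XI\|^2 .
\]

\begin{lemma}\label{lem:pestov}
Let $(M,g)$ be closed and without conjugate points, let $I\in C^\infty(SM)$, and let $f=XI$. Then $Z=(X-U)\vg I$ satisfies
\[
\|Z\|\le\|\vg f\|,\qquad \hg f=X(\vg f-Z)-UZ .
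\]
\end{lemma}

\begin{proof}
The Riccati equation says that $(X+U)(X-U)=X^2+R$. Therefore $\|Z\|^2=\|X\vg I\|^2-(R\vg I,\vg I)$, and the inequality follows from the Pestov identity. The commutation formulas give
\[
(X+U)Z=(X^2+R)\vg I=X\vg f-\hg f .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:compact}]
Identify $(TM,g_j)$ with $(TM,g_0)$ by the positive symmetric isometry, which tends to the identity in $C^1$. Everything is then defined on $SM$. The $f_j$ remain polynomials and change by $o(1)$ in $L^2$. The fields $X_j$ converge uniformly to $X$ and have bounded divergence.

Since $f_j$ has fixed degree, $\|\vg f_j\|$ is bounded. Lemma \ref{lem:pestov} gives
\begin{equation}\label{eq:hf}
\hg_jf_j=X_jY_j-U_jZ_j ,
\end{equation}
with $Y_j,Z_j$ bounded in $L^2$ and $U_j$ uniformly bounded. Pass to a subsequence such that $f_j\rightharpoonup f$ and $Y_j\rightharpoonup Y$. Clearly $\dv f=0$.

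\emph{Strong convergence.} Work in a chart $\Omega$ with an orthonormal frame $e_1,\dots,e_n$, so that $SM|_\Omega=\Omega\times S^{n-1}$. Adding $X_j(f_jv)$ to \eqref{eq:hf} gives the full horizontal gradient of $f_j$. Pairing it with $e_a$, we find
\begin{equation}\label{eq:local}
e_af_j=X_jy_{j,a}+r_{j,a},
\end{equation}
with $y_{j,a}$ and $r_{j,a}$ bounded in $L^2$.

Fix $\chi\in C_c^\infty(\Omega)$ and put $u_j=\chi(f_j-f)\rightharpoonup0$. Fix a nonzero even bump function $\vartheta\ge0$ supported in $[-1,1]$, and for small $\varepsilon>0$ put
\[
\vartheta_\varepsilon(v,\xi)=\vartheta\Bigl(\frac{\xi(v)}{\varepsilon|\xi|}\Bigr).
\]
Let $B_{a,v}$ be a pseudodifferential operator of order $-1$ on $\Omega$, depending smoothly on $v\in S^{n-1}$, with principal symbol $i\xi(e_a)|\xi|^{-2}\vartheta_\varepsilon(v,\xi)$. The functions
\[
w_{j,a}(\cdot,v)=\chi B_{a,v}\bigl[u_j(\cdot,v)\bigr]
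\]
are bounded in $H^1$. They and their $v$-derivatives tend to $0$ in $L^2$.

Test \eqref{eq:local} against $w_{j,a}$ and sum over $a$. The left side is $(Q_\varepsilon u_j,u_j)+o(1)$, where $Q_\varepsilon$ is an operator of order zero on symmetric tensors whose principal symbol is the quadratic form
\[
q_\varepsilon(\xi)(u)=\int_{S^{n-1}}\vartheta_\varepsilon(v,\xi)\,|u(v)|^2\,dv .
\]
The right side is at most $C\sum_a\|Xw_{j,a}\|+o(1)$. The map $u_j\mapsto Xw_{j,a}$ has order zero. Its principal symbol is $O(\varepsilon)$ and is supported, for each $\xi$, on a set of vectors $v$ of measure $O(\varepsilon)$. Since $u_j\rightharpoonup0$, it follows that
\[
\limsup_j|(Q_\varepsilon u_j,u_j)|\le C\varepsilon^{3/2},
\]
with $C$ independent of $\varepsilon$.

As $\varepsilon\to0$, the form $\varepsilon^{-1}q_\varepsilon(\xi)$ converges uniformly to a positive multiple of $\int_{S^{n-1}\cap\ker\xi}|u|^2$. A symmetric tensor that vanishes on $\ker\xi$ is divisible by $\xi$. If its contraction $\iota_\xi u$ also vanishes, it is zero. Thus
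\[
\varepsilon^{-1}q_\varepsilon(\xi)(u)+|\xi|^{-2}|\iota_\xi u|^2\ge c|u|^2,
\]
with $c>0$ independent of small $\varepsilon$. Since $\dv u_j\to0$ in $H^{-1}$, G\aa rding's inequality gives $\limsup\|u_j\|^2\le C\varepsilon^{1/2}$. Hence $f_j\to f$ strongly.

\emph{The limit equation.} Let $J=\vg P$. As $P$ is parallel for $g_0$, both $X_jJ$ and $\vg X_jP$ tend to zero uniformly. Lemma \ref{lem:pestov}, applied to $g_j$ and $I=P$, shows that $U_jJ\to0$ in $L^2$. Pairing \eqref{eq:hf} with $J$ gives
\[
\langle\hg_jf_j,J\rangle=X_j\langle Y_j,J\rangle-\langle Y_j,X_jJ\rangle-\langle Z_j,U_jJ\rangle .
\]
In the limit, $\langle\hg f,J\rangle=X\langle Y,J\rangle$ as distributions. If $P$ has degree $d$, then $\grad P=J+d\,P(v)\,v$ and $XP=0$. So \eqref{eq:limit} holds with $y=\langle Y,J\rangle+d\,Pf$.
\end{proof}

Admissible sequences will mostly come from the following computation. Let $g=\bar g+h$ with $h$ small. Let $P$ be parallel for $\bar g$, and let $w$ be a symmetric tensor of the same degree. Regard $h$, $P$ and $w$ as functions on $T^*M$ by means of $\bar g$. The Hamiltonian of $g$ is that of $\bar g$ minus $h/2+O(h^2)$. Taking Poisson brackets, we obtain
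\begin{equation}\label{eq:bracket}
X_g(2P+w)=X_Ph+Dw+O\bigl(|h||\nabla h|+|h||\nabla w|+|w||\nabla h|\bigr),
\end{equation}
where the operators on the right are those of $\bar g$. All terms are homogeneous polynomials of the same degree.

\section{Parallel tensors and families of flats}

\begin{definition}
A \emph{family of flats} in $(M,g_0)$ consists of a closed manifold $\Fl$ with a smooth volume preserving action of $\R^k$, $k\ge2$, a smooth map $\Phi\colon\Fl\times\R^k\to TM$, and finitely many linear hyperplanes of $\R^k$, called \emph{walls}. Write $\partial_a$ for the generator corresponding to $a\in\R^k$. We require the following.
\begin{enumerate}
\item Each $\Phi(\omega,\cdot)$ is a linear isometry into a tangent space. The flow of $\partial_c$ moves $\Phi(\omega,a)$ by parallel transport along the geodesic with initial vector $\Phi(\omega,c)$.
\item $\Phi$ is a local diffeomorphism at $(\omega,a)$ when $a$ is off the walls.
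\item There are parallel symmetric tensors $P_i$ and polynomial maps $c_i\colon\R^k\to\R^k$ with $\grad P_i(\Phi(\omega,a))=\Phi(\omega,c_i(a))$. Off the walls, $a$ and the $c_i(a)$ span $\R^k$.
\end{enumerate}
\end{definition}

We need three examples.
\begin{enumerate}
\item[(a)] $V$ is a parallel unit vector field. Then $\Fl$ is the bundle of unit vectors $b\perp V$, with $\Phi=a_1V+a_2b$ and $P=V^\flat$. The only wall is $a_2=0$.
\item[(b)] $TM=E_1\oplus E_2$ is a parallel orthogonal splitting. Then $\Fl$ is the bundle of pairs of unit vectors $b_i\in E_i$, with $\Phi=a_1b_1+a_2b_2$ and $P(v_1+v_2)=|v_1|^2/2$. The walls are the two axes.
\item[(c)] $M=\Gamma\backslash G/K$ is locally symmetric of noncompact type and rank $k$, with $G$ connected. Let $\mathfrak g=\mathfrak k\oplus\mathfrak p$ be the Cartan decomposition, and let $\mathfrak a\cong\R^k$ be maximal abelian in $\mathfrak p$. Then $\Fl=\Gamma\backslash G/Z_K(\mathfrak a)$, with the Weyl chamber flow and the usual walls. The $P_i$ are generators of the $K$-invariant polynomials on $\mathfrak p$. By Chevalley's theorem, their gradients at a regular $a\in\mathfrak a$ span $\mathfrak a$.
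\end{enumerate}

The spectral theorem writes $L^2(\Fl)$ as a direct integral over $\nu\in(\R^k)^*$, in which $\partial_a$ is multiplication by $i\nu(a)$. An $L^2$ symmetric tensor $f$ gives a polynomial $a\mapsto f(\Phi(\cdot,a))$ with coefficients in $L^2(\Fl)$. We denote its component at $\nu$ by $\hat f(\nu,a)$.

\begin{prop}\label{prop:flats}
Suppose that $f\in L^2$ satisfies \eqref{eq:limit} for each $P_i$. Then, for almost every $\nu\ne0$ whose kernel is not a wall, $\hat f(\nu,\cdot)$ vanishes on $\ker\nu$.
\end{prop}

\begin{proof}
Pull \eqref{eq:limit} back by $\Phi$. For almost every unit vector $a$ we get
\[
\nu(c_i(a))\,\hat f(\nu,a)=\nu(a)\,\hat y_i(\nu,a).
\]
By Fubini's theorem, for almost every $\nu$ the function $\hat y_i(\nu,\cdot)$ is locally square integrable on the unit sphere, away from the walls. The left side is a polynomial in $a$, and $1/\nu(a)$ is not square integrable near any point of $\ker\nu$. So the left side vanishes at every $a\in\ker\nu$ off the walls. At such a point some $\nu(c_i(a))$ is nonzero, and therefore $\hat f(\nu,a)=0$. These points are dense in $\ker\nu$.
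\end{proof}

\section{Symmetric tensors on the model spaces}

\subsection{Irreducible symmetric spaces}
In this subsection $M$ is as in example (c), with $G$ simple and $k\ge2$. In particular $\dim M\ge5$.

\begin{lemma}\label{lem:symbol}
Let $0\ne\xi\in\mathfrak p^*$. For a dense set of $v\in\ker\xi$ there is an $i$ with $\xi(\grad P_i(v))\ne0$.
\end{lemma}

\begin{proof}
These functions are polynomials in $v$, so it suffices to find one such $v$. By Kostant's convexity theorem \cite{Kos73}, the restrictions to $\mathfrak a$ of the $K$-translates of $\xi$ fill the convex hull of a nonzero Weyl group orbit. This hull has interior points, because the Weyl group acts irreducibly. Since $k\ge2$, we may therefore assume that $\xi|_{\mathfrak a}$ is not a multiple of a root. Any regular $v\in\mathfrak a\cap\ker\xi$ will then do.
\end{proof}

\begin{lemma}\label{lem:rigid}
Let $u$ be a solenoidal $L^2$ symmetric $2$-tensor with $\int_M\tr u=0$. Suppose that on $\Fl$, for all $a,b\in\mathfrak a$,
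\begin{equation}\label{eq:SV}
\partial_b^2u(a,a)-2\partial_a\partial_bu(a,b)+\partial_a^2u(b,b)=0 .
\end{equation}
Then $u=0$.
\end{lemma}

\begin{proof}
Equation \eqref{eq:SV} is a second order system on $M$. For $a=v\in\ker\xi$ and $b=\grad P_i(v)$, its symbol is $-\xi(b)^2u(v,v)$. By Lemma \ref{lem:symbol}, a tensor in the kernel of the symbol vanishes on $\ker\xi$. Together with $\dv u=0$ the system is thus elliptic, and $u$ is smooth.

We use the theorem of Katok and Spatzier \cite{KS94} that smooth real cocycles over the Weyl chamber flow are smoothly cohomologous to constant ones. In an orthonormal basis of $\mathfrak a$, it says that smooth functions $\omega_1,\dots,\omega_k$ on $\Fl$ with mean zero and $\partial_i\omega_l=\partial_l\omega_i$ are the derivatives $\partial_l$ of one smooth function.

The array
\[
\partial_m(\partial_iu_{jl}-\partial_ju_{il})-\partial_l(\partial_iu_{jm}-\partial_ju_{im})
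\]
has the symmetries of a curvature tensor. Its sectional values vanish by \eqref{eq:SV}, so it is zero. Hence there are smooth functions $\Omega_{ij}=-\Omega_{ji}$ of mean zero with $\partial_l\Omega_{ij}=\partial_iu_{jl}-\partial_ju_{il}$. Then
\[
\partial_i(u_{lj}+\Omega_{lj})=\partial_iu_{lj}+\partial_lu_{ij}-\partial_ju_{il}
\]
is symmetric in $i$ and $l$. The mean of $u$ over $\Gamma\backslash G$ is a traceless $K$-invariant form on $\mathfrak p$, so it is zero. A second application of the theorem gives smooth $\theta_j$ with $u_{lj}+\Omega_{lj}=\partial_l\theta_j$.

Almost every unit vector is uniquely of the form $\Phi(\omega,a)$ with $a$ in the open positive chamber. Put $w(\Phi(\omega,a))=\sum_j a_j\theta_j(\omega)$. Then $Xw=u$. All horizontal derivatives of $w$ are bounded, being derivatives of the $\theta_j$ along $\mathfrak p$ on $\Gamma\backslash G$.

Expand $w=\sum w_m$ in spherical harmonics on the fibers, and write $X=X_++X_-$, where $X_\pm$ changes the degree by $\pm1$. The $w_m$ are smooth. Since the horizontal derivative of $w$ is in $L^2$, we have $\|X_-w_m\|\to0$. In nonpositive curvature and dimension at least four, $\|X_-w_m\|\le\|X_+w_m\|$ for $m\ge1$ \cite[Section 5]{PSU15}. As $u$ has degree two, $X_+w_m=-X_-w_{m+2}$ for $m\ge3$. Therefore
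\[
\|X_-w_3\|\le\|X_-w_5\|\le\dots\to0 .
\]
It follows that $u=Xw_1+X_-w_3=Xw_1$. So $u$ is both potential and solenoidal, and $u=0$.
\end{proof}

\subsection{Products}\label{sub:products}
We treat two settings together. In both, $\bar g$ is a metric close to $g_0$ with a parallel orthogonal splitting $TM=E_1\oplus E_2$.
\begin{enumerate}
\item[(A)] $M=N_1\times N_2$, the metric $g_0$ is as in Theorem \ref{thm:product}, and $\bar g=g^1+g^2$ is a product metric.
\item[(B)] $M=\Gamma\backslash(G_1\times G_2)/K$ with $\Gamma$ irreducible, $g_0$ is locally symmetric, and $\bar g$ is parallel for $g_0$. In this setting we consider only tensors of mean zero, that is, orthogonal to the parallel ones.
\end{enumerate}
A symmetric tensor $u$ is a sum of parts $u_{ij}$ of degree $i$ on $E_1$ and degree $j$ on $E_2$. We have $D=D_1+D_2$, where $D_i$ differentiates along $E_i$, and $D_1D_2=D_2D_1$.

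On tensors of degree at most two in $E_i$, the operator $D_i$ has closed range in $L^2$. Let $\Pi_i$ and $\kappa_i$ be the orthogonal projections onto its range and its kernel. These projections, and the inverse of $D_i$ on its range, commute with the operators of the other factor. They are bounded on every $H^s$, uniformly as $\bar g\to g_0$ smoothly. We justify these statements in each setting.

In (A), they follow from elliptic theory on $N_i$. By transitivity, the kernels of $D$ on $N_i$ in degrees $0,1,2$ are $\R$, $0$ and $\R g^i$ when $\bar g=g_0$. By semicontinuity the same holds for nearby metrics, and this gives the uniformity.

In (B), we use the strong spectral gap: $G_i$ has no almost invariant vectors in the orthogonal complement of the constants in $L^2(\Gamma\backslash G)$; see \cite{KeS09}. Since $\exp\mathfrak p_i$ generates $G_i$, this gives $\|u\|\le C\|\nabla^{E_i}u\|$. The Weitzenb\"ock formula for symmetric tensors, in nonpositive curvature, gives $\|\nabla^{E_i}u\|\le C\|D_iu\|$. So the range is closed and $\kappa_i=0$. The operators in question are defined by the representation of $G_i$ alone. Hence they commute with the other factor and with the Casimir operator of $G$. The latter is elliptic on tensors, which gives the $H^s$ bounds.

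In both settings $D_i$ is injective in degree one, and $\kappa_i\Pi_i=0$ in degree two. It follows that $M$ has no Killing fields. It also follows that the kernel of $D$ on $2$-tensors is $\R g^1\oplus\R g^2$ in (A) and zero in (B). Thus Korn's inequality for $2$-tensors is uniform in $\bar g$.

By a \emph{product tensor} we mean a sum of symmetric $2$-tensors pulled back from $N_1$ and from $N_2$.

\begin{lemma}\label{lem:decompose}
Let $p,q$ be smooth symmetric $2$-tensors and $F=D_1p+D_2q$. Then $F=D_1p'+D_2q'$ with $\|p'\|_{H^s}+\|q'\|_{H^s}\le C_s\|F\|_{H^s}$, and
\[
p-q=p'-q'+\tau+\varphi(x_1)g^2+\psi(x_2)g^1+D\zeta .
\]
Here $\tau$ is a product tensor, and $\tau,\varphi,\psi,\zeta$ are bounded in $H^s$ by $C_s\|(p,q)\|_{H^s}$. In setting \textup{(B)} the terms with $\tau,\varphi,\psi$ are absent.
\end{lemma}

\begin{proof}
Write $q_{20}=s_1+D_1\alpha$ and $p_{02}=s_2+D_2\beta$, with $\Pi_is_i=0$. Put
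\begin{align*}
p'&=(1-\kappa_1)p_{20}+(p_{11}+D_2\alpha)+(1-\kappa_1)s_2,\\
q'&=(1-\kappa_2)s_1+(q_{11}+D_1\beta)+(1-\kappa_2)q_{02}.
\end{align*}
Then $F_{30}=D_1p'_{20}$, $\Pi_1F_{21}=D_1p'_{11}$ and $(1-\Pi_1)F_{21}=D_2q'_{20}$. The symmetric formulas hold for $F_{03}$ and $F_{12}$. This proves the first claim. For the second, take $\tau=\kappa_1s_2-\kappa_2s_1$, $\psi g^1=\kappa_1p_{20}$, $\varphi g^2=-\kappa_2q_{02}$ and $\zeta=\beta-\alpha$.
\end{proof}

\begin{lemma}\label{lem:potential}
Let $u$ be an $L^2$ symmetric $2$-tensor, and put
\[
E(u)=D_2^2u_{20}-D_1D_2u_{11}+D_1^2u_{02}.
\]
If $D_1D_2E(u)=0$, then $D_1u=Dw$ for some distribution $w$.
\end{lemma}

\begin{proof}
The operator $E$ annihilates potential tensors, and $D_1$ commutes with $D$. After subtracting a potential tensor, we may assume that $u=s_1+m+s_2$, with parts of type $(2,0)$, $(1,1)$, $(0,2)$ and with $\Pi_is_i=0$. The hypothesis says that $(1-\kappa_1)(1-\kappa_2)E(u)=0$.

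Applying $\Pi_1\Pi_2$ gives $D_1D_2m=0$, so $m=0$. Applying $(1-\kappa_1-\Pi_1)\Pi_2$ gives $D_2^2(1-\kappa_1)s_1=0$, so $D_2(1-\kappa_1)s_1=0$. Likewise $D_1(1-\kappa_2)s_2=0$. Therefore $D_1u=D\bigl((1-\kappa_1)s_1+\kappa_2s_2\bigr)$.
\end{proof}

The warping terms $\varphi$ and $\psi$ are invisible to $F$, and need a geometric argument.

\begin{lemma}\label{lem:warp}
In setting \textup{(A)}, let $g\in\Nc(M)$ satisfy
\[
\|g-\bar g-\varphi(x_1)g^2-\psi(x_2)g^1\|_{C^0}\le\sigma,\qquad
\|\varphi\|_{C^1}+\|\psi\|_{C^1}\le\delta,
\]
with $\delta$ small. Then $\osc\varphi+\osc\psi\le C(\sigma+\delta^{3/2})$.
\end{lemma}

\begin{proof}
We may assume that $\sigma\le\delta$. Fix $1\ne\gamma\in\pi_1(N_2)$, and let $\ell$ be the least $g^2$-length in its free homotopy class. The cover $\tilde M/C(\gamma)$ is the product of $N_1$ and a cover of $N_2$. By Lemma \ref{lem:basic}(2), the downward gradient flow of $d_\gamma$ pushes a slice $N_1\times\{\mathrm{pt}\}$ into any neighborhood of the compact minimum set. The deformed slice projects onto $N_1$, since the projection has degree one modulo two. So the minimum set also projects onto $N_1$.

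Hence there is a $g$-shortest loop $c=(c_1,c_2)$ in the class of $\gamma$ such that $c_1$ passes through a maximum point of $\varphi$. Comparison with a loop over a minimum point gives
\[
\mathrm{length}_g(c)\le\ell\,(1+\tfrac12\min\varphi)+C\sigma .
\]
The $\bar g$-length of $c$ is at least $(\ell^2+\mathrm{length}(c_1)^2)^{1/2}$, and at most $\ell+C\delta$. So $c_1$ has length at most $C\delta^{1/2}$, and $\varphi\ge\max\varphi-C\delta^{3/2}$ along $c$. Since $g\ge(1+\varphi-C\sigma)g^2$, we get
\[
\mathrm{length}_g(c)\ge\ell\,(1+\tfrac12\max\varphi)-C(\sigma+\delta^{3/2}).
\]
This bounds $\osc\varphi$. The argument for $\psi$ is the same.
\end{proof}

\section{Proofs of Theorems \ref{thm:center}, \ref{thm:rank} and \ref{thm:product}}

In each proof we take a sequence $g_j\to g_0$ in $\Nc(M)$ for which the conclusion fails, and we pass to subsequences freely. Constants do not depend on $j$.

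\begin{proof}[Proof of Theorem \ref{thm:center}]
The condition $\nabla V_g=0$ is closed by Lemma \ref{lem:basic}(3). For openness, suppose that $V=V_{g_0}$ is parallel but that no $V_j=V_{g_j}$ is a Killing field. Rescale the metrics so that all periods equal one.

In this proof a bar denotes the average of a tensor over the flow of $V_j$. We have $\|T-\bar T\|_{H^s}\le C_s\|\Lie_{V_j}T\|_{H^s}$, and $\bar g_j\to g_0$ smoothly.

Among vector fields orthogonal to the Killing fields of $g_0$, let $W_j$ minimize the $L^2$ norm $\eta_j$ of
\[
f_j=\Lie_{V_j+W_j}\,g_j .
\]
The minimizer exists by Korn's inequality, and it is smooth by ellipticity. We claim that
\begin{equation}\label{eq:weak}
\|W_j\|_{H^{-1}}\le C\eta_j .
\end{equation}

Drop the index $j$ while proving this. Since $V^\flat$ is closed and $|V|=1$, we have $\Lie_VV^\flat=0$, that is, $(\Lie_Vg)(V,\cdot)=0$. With $y=g(V,W)$, it follows that
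\[
f(V,\cdot)=dy+[V,W]^\flat,\qquad f(V,V)=2Vy .
\]
The second identity gives $\|y-\bar y\|_{L^2}\le C\eta$. The first then gives
\[
[V,W]+g^{-1}d\bar y=O(\eta)\quad\text{in }H^{-1}.
\]
Averaging removes the bracket and leaves $\overline{g^{-1}}\,d\bar y=O(\eta)$. So $d\bar y$, $[V,W]$ and $W-\bar W$ are all $O(\eta)$ in $H^{-1}$. Hence $\Lie_Vg+\Lie_{\bar W}g=O(\eta)$ in $H^{-2}$. Averaging again, we find that $\Lie_{\bar W}\bar g$, and with it $\Lie_W\bar g$, is $O(\eta)$ in $H^{-2}$. Korn's inequality now gives \eqref{eq:weak}.

In particular $\eta_j>0$, since otherwise $V_j$ would be a Killing field. We have $f_j=X_jI_j$ with $I_j(v)=2g_j(V_j+W_j,v)$. By minimality, $f_j\perp\Lie_Wg_j$ for every $W$ orthogonal to the Killing fields of $g_0$. This gives $\|\dv f_j\|_{H^{-1}}=o(\eta_j)$. So $f_j/\eta_j$ is admissible. By Proposition \ref{prop:compact} it converges to a solenoidal tensor $f$ of norm one that satisfies \eqref{eq:limit}.

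By \eqref{eq:weak} we may write $f=A+\Lie_Wg_0$. Here $W$ and $A$ are the limits, as distributions, of $W_j/\eta_j$ and $\Lie_{V_j}g_j/\eta_j$. Thus $A(V,\cdot)=0$, and $A$ has average zero over the flow of $V$.

Now apply Proposition \ref{prop:flats} to example (a). It gives $\nu_1\hat f(\nu,(\nu_2,-\nu_1))=0$, that is,
\[
\partial_1\bigl(\partial_2^2f(V,V)-2\partial_1\partial_2f(V,b)+\partial_1^2f(b,b)\bigr)=0 .
\]
The expression in parentheses vanishes for potential tensors. So $\Lie_V^3A=0$. As $A$ is periodic with average zero, $A=0$. Then $f$ is both potential and solenoidal, which contradicts $\|f\|=1$.

The last assertion of the theorem follows from the center theorem in nonpositive curvature.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rank} when the universal cover is irreducible]
Let $g_j\to g_0$ in $C^2$. After passing to a finite cover, we are in example (c). Put $g_j$ in the solenoidal gauge and rescale it by a constant. We then have $g_j=g_0+h_j$ with
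\[
\dv h_j=0,\qquad \int_M\tr h_j=0,\qquad h_j\ne0 .
\]
Moreover $h_j\to0$ in $C^1$, and the curvatures remain bounded. Let $\delta_j=\|h_j\|_{H^1}$ and $u_j=h_j/\delta_j$.

For each generator $P_i$, choose $w_{j,i}\perp\ker D$ so that
\[
F_{j,i}=X_{P_i}u_j+Dw_{j,i}
\]
is solenoidal. The $w_{j,i}$ are bounded in $H^1$. By \eqref{eq:bracket}, $X_j(2P_i/\delta_j+w_{j,i})=F_{j,i}+o(1)$ in $L^2$. So these sequences are admissible, and $F_{j,i}$ converges strongly in $L^2$.

The first order operator
\[
(u,(w_i))\mapsto\bigl(\dv u,\,(X_{P_i}u+Dw_i)\bigr)
\]
has injective symbol. Indeed, an element of the kernel of the symbol at $\xi$ satisfies $\iota_\xi u=0$ and
\[
\xi(\grad P_i(v))\,u(v,v)+\xi(v)\,w_i(v)=0 .
\]
By Lemma \ref{lem:symbol}, $u$ vanishes on $\ker\xi$. So $u=0$, and then $w_i=0$.

The elliptic estimate and Rellich's theorem now show that $u_j\to u$ and $w_{j,i}\to w_i$ strongly in $H^1$. In particular $u\ne0$. Each tensor $X_{P_i}u+Dw_i$ satisfies \eqref{eq:limit}.

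By Moore's theorem \cite{Moo66}, every nontrivial one-parameter subgroup of the Weyl chamber flow is ergodic. So the set of $\nu\ne0$ whose kernel is a wall has spectral measure zero. For almost every other $\nu\neq0$, Proposition \ref{prop:flats} gives $\nu(c_i(a))\hat u(\nu,a)=0$ for all $i$ and all $a\in\ker\nu$. Hence $\hat u(\nu,\cdot)$ vanishes on $\ker\nu$. Evaluating it at $\nu(b)a-\nu(a)b$ gives \eqref{eq:SV}. By Lemma \ref{lem:rigid}, $u=0$, which is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:product} and of the remaining case of Theorem \ref{thm:rank}]
These are the settings (A) and, after passing to a finite cover, (B) of Section \ref{sub:products}. Put $g_j$ in the solenoidal gauge. Let $\bar g_j$ be its $L^2$-orthogonal projection onto the product tensors in (A), and onto the parallel tensors in (B). In (A) this projection averages each diagonal block over the other factor. In both settings it preserves solenoidal tensors.

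Thus $\bar g_j\to g_0$ smoothly, and $h_j=g_j-\bar g_j$ is nonzero, solenoidal, and orthogonal to the product (respectively parallel) tensors. The operators $D$ and $D_i$ applied to the $j$-th terms below are those of $\bar g_j$.

Choose $w_j\perp\ker D$ so that
\[
F_j=D_1h_j+Dw_j=D_1(h_j+w_j)+D_2w_j
\]
is solenoidal for $\bar g_j$. Then $\|w_j\|_{H^s}\le C_s\|h_j\|_{H^s}$ for all $s\geq 1$. Fix $s>\frac12\dim M+3$, and put
\[
\delta_j=\|h_j\|_{H^s},\qquad\sigma_j=\|F_j\|_{H^s},\qquad\eta_j=\|F_j\|_{L^2}.
\]
We claim that
\begin{equation}\label{eq:h}
\|h_j\|_{L^2}\le C(\sigma_j+\delta_j^{3/2}).
\end{equation}

Drop the index $j$ while proving this. Lemma \ref{lem:decompose} gives
\[
h=\tau+\varphi g^2+\psi g^1+D\zeta+O(\sigma),
\]
where $\tau,\varphi,\psi,\zeta$ are $O(\delta)$ in $C^3$. In (B) only $D\zeta$ is present. It is orthogonal to $h$, and \eqref{eq:h} follows.

In (A), regard $\zeta$ as a vector field, so that $D\zeta=\frac12\Lie_\zeta\bar g$. Pull $g$ back by the time-one flow of $-\zeta/2$. The result is a metric without conjugate points equal to
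\[
\bar g+\tau+\varphi g^2+\psi g^1+O(\sigma+\delta^2).
\]
Lemma \ref{lem:warp}, applied with the product metric $\bar g+\tau$, shows that $\varphi$ and $\psi$ are constant up to $O(\sigma+\delta^{3/2})$. Absorb these constants into $\tau$. Also absorb into $\tau$ the contribution of the mean of each component of $\zeta$ over the other factor. We get
\[
h-\tau-\tfrac12\Lie_\zeta g_0=\tfrac12\Lie_\zeta(\bar g-g_0)+O(\sigma+\delta^{3/2}),
\]
where the three terms on the left are now mutually orthogonal. The first term on the right is $o(\|\zeta\|_{H^1})$ in $L^2$, so Korn's inequality lets us absorb it on the left. This proves \eqref{eq:h}.

All Sobolev norms of $h_j$ and $F_j$ are bounded. By interpolation, $\delta_j\le C\|h_j\|_{L^2}^{9/10}$ and $\sigma_j\le C\eta_j^{9/10}$. Since $\delta_j\to0$, \eqref{eq:h} gives $\delta_j\le C\eta_j^{81/100}$. Hence $\eta_j>0$ and $\delta_j^2=o(\eta_j)$.

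Apply \eqref{eq:bracket} with $P=|v_1|^2/2$, for which $X_P=D_1$. It shows that $F_j/\eta_j$ differs from an admissible sequence by $o(1)$ in $L^2$. So $F_j/\eta_j$ converges to a solenoidal tensor $f$ of norm one that satisfies \eqref{eq:limit}.

By the first part of Lemma \ref{lem:decompose} and weak compactness,
\[
f=D_1p+D_2q=D_1u+Dq,\qquad u=p-q,
\]
with $p,q\in L^2$. The operators are now those of $g_0$. Proposition \ref{prop:flats}, applied to example (b), gives
\[
\nu_1\nu_2\,\hat u(\nu,(\nu_2,-\nu_1))=0 .
\]
This is the equation $D_1D_2E(u)=0$. By Lemma \ref{lem:potential}, $f$ is potential. Hence $f=0$, which is a contradiction.

It remains to prove the last assertion of Theorem \ref{thm:product}. Suppose that $g\in\Nc(M)$ is isometric to a product of two closed surfaces. Both factors have no conjugate points, and they have negative Euler characteristic because $\chi(M)\neq0$. Their geodesic flows are transitive by \cite{Ebe72}. So the set of such metrics is open.

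If a sequence of such metrics converges smoothly, the factors have uniform bounds on diameter, injectivity radius, and all derivatives of curvature. By the Cheeger--Gromov compactness theorem they subconverge. The limit metric on $M$ is then isometric to the product of their limits. So the set is also closed.
\end{proof}

\begin{thebibliography}{GLPS88}

\bibitem[BGS85]{BGS85} W.~Ballmann, M.~Gromov and V.~Schroeder, \emph{Manifolds of nonpositive curvature}, Birkh\"auser, 1985.

\bibitem[BI94]{BI94} D.~Burago and S.~Ivanov, Riemannian tori without conjugate points are flat, \emph{Geom. Funct. Anal.} 4 (1994), 259--269.

\bibitem[BK91]{BK91} K.~Burns and G.~Knieper, Rigidity of surfaces with no conjugate points, \emph{J. Differential Geom.} 34 (1991), 623--650.

\bibitem[Bur92]{Bur92} K.~Burns, The flat strip theorem fails for surfaces with no conjugate points, \emph{Proc. Amer. Math. Soc.} 115 (1992), 199--206.

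\bibitem[CDS00]{CDS00} C.~Croke, N.~Dairbekov and V.~Sharafutdinov, Local boundary rigidity of a compact Riemannian manifold with curvature bounded above, \emph{Trans. Amer. Math. Soc.} 352 (2000), 3937--3956.

\bibitem[CG26]{CG26} J.~Chen and J.~Ge, The parallel postulate characterizes the Euclidean plane, arXiv:2611.27197.

\bibitem[CK94]{CK94} C.~Croke and B.~Kleiner, Conjugacy and rigidity for manifolds with a parallel vector field, \emph{J. Differential Geom.} 39 (1994), 659--680.

\bibitem[CK98]{CK98} C.~Croke and B.~Kleiner, A rigidity theorem for simply connected manifolds without conjugate points, \emph{Ergodic Theory Dynam. Systems} 18 (1998), 807--812.

\bibitem[CS86]{CS86} C.~Croke and V.~Schroeder, The fundamental group of compact manifolds without conjugate points, \emph{Comment. Math. Helv.} 61 (1986), 161--175.

\bibitem[Ebe72]{Ebe72} P.~Eberlein, Geodesic flow in certain manifolds without conjugate points, \emph{Trans. Amer. Math. Soc.} 167 (1972), 151--170.

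\bibitem[Ebe73]{Ebe73} P.~Eberlein, When is a geodesic flow of Anosov type? I, \emph{J. Differential Geom.} 8 (1973), 437--463.

\bibitem[Ebe83]{Ebe83} P.~Eberlein, Rigidity of lattices of non-positive curvature, \emph{Ergodic Theory Dynam. Systems} 3 (1983), 47--85.

\bibitem[Ebi70]{Ebi70} D.~Ebin, The manifold of Riemannian metrics, \emph{Proc. Sympos. Pure Math.} 15 (1970), 11--40.

\bibitem[GaG04]{GaG04} J.~Gasqui and H.~Goldschmidt, \emph{Radon transforms and the rigidity of the Grassmannians}, Ann. of Math. Studies 156, Princeton, 2004.

\bibitem[Ge26]{Ge26} J.~Ge, The Burns--Knieper conjecture, arXiv:2612.18642.

\bibitem[GG23]{GG23} J.~Ge and L.~Guijarro, Bounded distance geodesic foliations in Riemannian planes, \emph{J. Reine Angew. Math.} 798 (2023), 293--306.

\bibitem[GL19]{GL19} C.~Guillarmou and T.~Lefeuvre, The marked length spectrum of Anosov manifolds, \emph{Ann. of Math.} 190 (2019), 321--344.

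\bibitem[GLPS88]{GLPS88} F.~Golse, P.-L.~Lions, B.~Perthame and R.~Sentis, Regularity of the moments of the solution of a transport equation, \emph{J. Funct. Anal.} 76 (1988), 110--125.

\bibitem[Gre58]{Gre58} L.~Green, A theorem of E.~Hopf, \emph{Michigan Math. J.} 5 (1958), 31--34.

\bibitem[GW71]{GW71} D.~Gromoll and J.~Wolf, Some relations between the metric structure and the algebraic structure of the fundamental group in manifolds of nonpositive curvature, \emph{Bull. Amer. Math. Soc.} 77 (1971), 545--552.

\bibitem[Hop48]{Hop48} E.~Hopf, Closed surfaces without conjugate points, \emph{Proc. Nat. Acad. Sci. USA} 34 (1948), 47--51.

\bibitem[IK14]{IK14} S.~Ivanov and V.~Kapovitch, Manifolds without conjugate points and their fundamental groups, \emph{J. Differential Geom.} 96 (2014), 223--240.

\bibitem[KeS09]{KeS09} D.~Kelmer and P.~Sarnak, Strong spectral gaps for compact quotients of products of $\mathrm{PSL}(2,\R)$, \emph{J. Eur. Math. Soc.} 11 (2009), 283--313.

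\bibitem[Kos73]{Kos73} B.~Kostant, On convexity, the Weyl group and the Iwasawa decomposition, \emph{Ann. Sci. \'Ecole Norm. Sup.} 6 (1973), 413--455.

\bibitem[KS94]{KS94} A.~Katok and R.~Spatzier, First cohomology of Anosov actions of higher rank abelian groups and applications to rigidity, \emph{Publ. Math. IH\'ES} 79 (1994), 131--156.

\bibitem[LY72]{LY72} H.~B.~Lawson and S.-T.~Yau, Compact manifolds of nonpositive curvature, \emph{J. Differential Geom.} 7 (1972), 211--228.

\bibitem[Moo66]{Moo66} C.~Moore, Ergodicity of flows on homogeneous spaces, \emph{Amer. J. Math.} 88 (1966), 154--178.

\bibitem[OAI26]{OAI26} OpenAI, A three-manifold without conjugate points and without a nonpositively curved metric, preprint, 2026, \url{https://github.com/openai/math}.

\bibitem[PSU15]{PSU15} G.~Paternain, M.~Salo and G.~Uhlmann, Invariant distributions, Beurling transforms and tensor tomography in higher dimensions, \emph{Math. Ann.} 363 (2015), 305--362.

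\end{thebibliography}
\end{document}
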